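\documentclass[twoside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Ancient flows with entropy less than three]{Simply Connected Ancient Mean Curvature Flows\\ with Entropy Less than Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a properly embedded, simply connected ancient mean curvature flow in $\R^3$ with entropy less than $3$ is convex. The only possible exceptions are compact flows whose blow-down is the round sphere with multiplicity two, and these have entropy exactly $8/e$. The bound $3$ is sharp.

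Apart from that case, such a flow is therefore a plane, a shrinking sphere, an ancient oval, the bowl soliton, or a convex flow sweeping out a slab.

The main step is a slab theorem for flows whose blow-down is a plane of multiplicity two. It comes from an almost conserved Gaussian volume and a topological lemma which excludes catenoidal necks.
\end{abstract}
\maketitle

\section{Introduction}

Every blow-up limit of a mean curvature flow is ancient, which has made the classification of ancient flows a central problem of the subject. Most of what is known concerns flows that are either convex or have a blow-down of multiplicity one.

Wang \cite{Wa} proved that a nonflat convex ancient flow either sweeps out all of space or lies in a slab. By Bourni, Langford and Lynch \cite{BLL}, the first alternative means that the flow is noncollapsed, and the second that its blow-down is a plane of multiplicity two. In $\R^3$ the noncollapsed flows were classified by Brendle and Choi \cite{BC} and by Angenent, Daskalopoulos and Sesum \cite{ADS}. Many collapsed ones were constructed by Bourni, Langford and Tinaglia \cite{BLT1,BLT2}.

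Choi, Haslhofer and Hershkovits \cite{CHH} obtained convexity as a conclusion: it holds for all ancient flows in $\R^3$ with entropy at most that of the cylinder, about $1.52$. Bamler and Lai \cite{BL} recently treated cylindrical blow-downs in all dimensions. These results do not reach the collapsed flows just mentioned, which have entropy $2$.

Assuming only properness, Chini and M\o ller \cite{CM} showed that the convex hull of the set reached by an ancient flow is a hyperplane, a slab, a halfspace or all of space; see also \cite{MSS}. In this generality the halfspace does occur \cite{Ma}, and there are many nonconvex examples \cite{AY,BLM,MP,MY}.

In the collapsed range, convexity has been derived from an entropy bound in two settings. Chini \cite{Ch} proved it for simply connected embedded translating solitons in a slab of $\R^3$ with entropy less than $3$, and Gama, Mart\'in and M\o ller \cite{GMM} went on to study translators of higher entropy. Choi, Seo, Su and Zhao proved it for embedded ancient curve shortening flows with entropy less than $3$; see \cite{CSSZ} and the references there.

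In this paper we prove the corresponding theorem for arbitrary simply connected ancient flows of surfaces. Theorem~\ref{thm:convex} below removes both the soliton assumption and the slab assumption from Chini's convexity theorem. For simply connected flows it raises the entropy bound in the convexity theorem of \cite{CHH} from $1.52$ to $8/e\approx2.94$, and to the optimal value $3$ if the flow is noncompact. On the way, Theorem~\ref{thm:slab} gives Wang's slab alternative for these flows before they are known to be convex.

We assume no curvature bound, no sign of the mean curvature and no symmetry. In particular it is not known at the outset that the convergence to the blow-down is smooth, and this is the main difficulty.

\section{Preliminaries}

\begin{definition}\label{def:flow}
An \emph{ancient flow} is a family of smooth connected surfaces $M_t\subset\R^3$, $t\in(-\infty,T)$, $T\le\infty$, moving by mean curvature, whose spacetime track $\M$ is a smooth, properly embedded hypersurface of $\R^3\times(-\infty,T)$. It is \emph{simply connected} if every $M_t$ is, and \emph{convex} if every $M_t$ bounds a convex domain.
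\end{definition}

We write $X=(x,y)\in\R^2\times\R$ and call the $y$-direction vertical. Balls are denoted $B_r\subset\R^3$ and discs $D_r\subset\R^2$. The unit normal is $\nu=(\nu_x,\nu_y)$, so that $|\nabla y|=|\nu_x|$, and $\vec H=-H\nu$. Positive constants $C,c$ are absolute unless stated otherwise. For $Z=(X_0,t_0)$ and $\tau=t_0-t>0$ put
\[
\rho_Z=\frac{1}{4\pi\tau}e^{-|X-X_0|^2/4\tau},\qquad \Theta(Z,r)=\int_{M_{t_0-r^2}}\rho_Z .
\]
We write $\rho$ if $Z=0$. The \emph{entropy} of a surface is the supremum of its Gaussian areas over all centers and scales, and the entropy $\lambda$ of a flow is the supremum of all $\Theta(Z,r)$. The plane, sphere and cylinder have entropies $1$, $4/e$ and $\sqrt{2\pi/e}$. We use the following known results.

\smallskip
\noindent\textbf{(F1) Monotonicity} \cite{Hu,Ec}. With $\phi=H-\langle X-X_0,\nu\rangle/2\tau$ one has $\frac{d}{dt}\int\rho_Z=-\int\phi^2\rho_Z$. Thus $\Theta(Z,r)$ is nondecreasing in $r$, and it tends to $\lambda$. If $Z\in\M$, then $f(X_0)\le\int_{M_t}f\rho_Z$ for every convex $f\geq0$ on $\R^3$ of polynomial growth. In particular $\Theta(Z,r)\geq1$.

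\smallskip
\noindent\textbf{(F2) Limits} \cite{I1,W1,W3}. Flows of bounded entropy subconverge to a unit-regular, cyclic, integral Brakke flow, and the ratios $\Theta$ converge. By a \emph{point} of the limit we mean a spacetime point of Gaussian density at least $1$; these are the limits of points of the approximating flows. Where the density equals $1$, the convergence is smooth in a backward parabolic neighborhood. We call such points \emph{regular}.

\smallskip
\noindent\textbf{(F3) Shrinkers of genus zero} \cite{I2,Br}. If the flows in (F2) have genus zero and the limit is self-similarly shrinking, then it is an integer multiple of a plane, a round sphere or a round cylinder. Indeed, Ilmanen showed that the support is a smooth embedded shrinker of no larger genus, and Brendle classified those of genus zero. (Ilmanen's proof is written for blow-ups, but uses only the bounds on genus and area ratios.) By a diagonal argument this applies to all blow-downs and tangent flows of such limits.

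\smallskip
\noindent\textbf{(F4) Low entropy} \cite[Theorem 1.2]{CHH}. An ancient, unit-regular, cyclic, integral Brakke flow in $\R^3$ with entropy at most $\sqrt{2\pi/e}$ is a plane, a shrinking sphere, a shrinking cylinder, a bowl soliton or an ancient oval. All are convex, and all but the plane have $H>0$. Flows given only up to some time are covered, since a smooth time slice can be continued as a Brakke flow of this kind.

\smallskip
\noindent\textbf{(F5) Local Gauss--Bonnet estimate} \cite[Theorem 3]{I2}. A properly embedded surface $S$ of genus zero and entropy at most $2$ satisfies $\int_{S\cap B_r}|A|^2\le C+C\int_{S\cap B_{2r}}H^2$.

\smallskip
Consider a flow of genus zero with $\lambda\le2$. Integrating the evolution of the area and the equation $(\partial_t-\Delta)y^2=-2|\nu_x|^2$ against a cutoff function, and using (F5), we get for balls with any center
\begin{equation}\label{eq:local}
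\int_{t-r^2}^{t}\int_{B_r}|A|^2\le Cr^2,\qquad
\int_{t-r^2}^{t}\int_{B_r}|\nu_x|^2\le Cr^2\sup y^2 .
\end{equation}
Here the integrals are over the flow, and the supremum is over its part in $B_{2r}\times[t-r^2,t]$. Finally, if $0\in\M$, then $\Theta\geq1$ and the entropy bound give an absolute constant $k_0$ with
\begin{equation}\label{eq:area}
\area\big(M_t\cap B_{k_0\sqrt{-t}}\big)\geq c|t|\qquad(t<0).
\end{equation}

\section{Main results}

The topological hypothesis enters through the following lemma about a single surface.

\begin{lemma}[Two-Disc Lemma]\label{lem:discs}
There is $\kappa_0>0$ with the following property. Let $S\subset\R^3$ be a connected, simply connected, properly embedded surface of entropy at most $2$, with $|y|\le\eps\le1$ on $S\cap B_8$. Put
\[
\kappa=\eps^{1/2}\Big(1+\int_{S\cap B_8}H^2\Big),\qquad S(R)=S\cap B_8\cap\{|x|\le R\}.
\]
\begin{enumerate}[(i)]
\item If $\kappa\le\kappa_0$, there are $R\in[2,3]$ and $N\in\{0,1,2\}$ such that $\partial S(R)$ consists of $N$ graphs over $\partial D_R$, along which $|\nu_x|\le\frac12$. For every smooth radial function $\psi(x)$,
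\begin{equation}\label{eq:mass}
\Big|\int_{S(R)}\psi-N\int_{D_R}\psi\,dx\Big|\le C_\psi\,\kappa .
\end{equation}
\end{enumerate}
Assume in addition that
\begin{equation}\tag{$*$}
(0,0,\pm5)\ \text{ lie in unbounded components of }\ \R^3\setminus(S\cup\overline B_4).
\end{equation}
\begin{enumerate}[(i)]\setcounter{enumi}{1}
\item If $\kappa\le\kappa_0$ and $N\geq1$, then $S(R)$ is a union of $N$ disjoint discs.
\item Whatever the size of $\kappa$, we have $\int_{S\cap B_2}|A|^2\le C\int_{S\cap B_8}H^2+C\eps^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{theorem}[Slab Theorem]\label{thm:slab}
Suppose that a simply connected ancient flow of finite entropy has a plane of multiplicity two as a blow-down. Then, after a rigid motion and a parabolic rescaling, $M_t\subset\{|y|<1\}$ for all $t$.

Moreover, for every $\eps>0$ there is $s(\eps)<\infty$ with the following property. If $(x_0,y_0)\in M_{t_0}$ and $t\le t_0-s(\eps)$, then the part of $M_t$ over $D_{1/\eps}(x_0)$ consists of two graphs, $\eps$-close in $C^2$ to the planes $y=1$ and $y=-1$.
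\end{theorem}

\begin{theorem}[Convexity below Entropy Three]\label{thm:convex}
Let $\M$ be a simply connected ancient flow in $\R^3$ with entropy $\lambda<3$. Then either $\M$ is convex, or its time slices are compact, its blow-down is the round sphere with multiplicity two, and $\lambda=8/e$.
\end{theorem}

\begin{remark}
The number $3$ is optimal. A graphical ancient trombone with three asymptotic lines \cite{AY,CSSZ}, multiplied by $\R$, is simply connected, has entropy $3$ and is not convex. The topological hypothesis cannot be dropped from either theorem: the static catenoid has entropy $2$ and a double plane as its blow-down, and it is neither convex nor contained in a slab.

We do not know whether the second alternative in Theorem~\ref{thm:convex} occurs. A candidate would be a pair of concentric spheres joined by one small neck.
\end{remark}

The first corollary improves the convex hull theorem of \cite{CM} for these flows to a description of the set of reach $\mathcal R=\bigcup_tM_t$ itself.

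\begin{corollary}[Classification and Sets of Reach]\label{cor:reach}
A simply connected ancient flow with $\lambda<3$ and $\lambda\neq8/e$ is a static plane, a shrinking sphere, an ancient oval, a bowl soliton, or a convex flow of entropy $2$ whose enclosed domains exhaust an open slab. Except for the plane, $\mathcal R$ is all of $\R^3$ or an open slab, minus the convex set of points that are enclosed at all times.
\end{corollary}

\begin{corollary}[Ancient Flows of Two-Spheres]\label{cor:spheres}
Every ancient flow of embedded two-spheres in $\R^3$ with $\lambda<8/e$ is convex. If it lies in a slab, it is symmetric across the midplane of the smallest such slab. If it is rotationally symmetric, it is the shrinking sphere, the ancient oval or the ancient pancake of \cite{BLT1}, up to rigid motions, time shifts and scaling.
\end{corollary}

\begin{remark}
The convex flows in a slab form a large class \cite{BLT2}, and we do not classify them further. Our result is that, in this range of entropy, it contains all simply connected flows with a planar blow-down other than the plane itself.
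\end{remark}

\section{Proofs}

Several ideas below have precedents. The choice of a good radius in Lemma~\ref{lem:discs} is in the spirit of Simon \cite{Si} and Ilmanen \cite{I2}. The gap between two sheets was studied as a positive solution of the linearized equation by White \cite{W0} and by Bamler and Kleiner \cite{BK}, and summing the increments of the width over dyadic scales goes back to Wang \cite{Wa}. Our proof of mean convexity is modeled on the sliding argument of Berestycki and Hamel \cite{BH} for reaction--diffusion fronts. The final passage to convexity follows White \cite{W2} and Spruck and Xiao \cite{SX}.

\begin{proof}[Proof of Lemma~\ref{lem:discs}]
(i) Put $E=1+\int_{S\cap B_8}H^2$. By (F5), $\int_{S(3)}|A|^2\le CE$. Testing $\Delta y=-H\nu_y$ with $y\zeta^2$, for a cutoff function $\zeta$, gives $\int_{S(3)}|\nu_x|^2\le C\eps E$. Let $\gamma=|\nabla|x||\le1$. By the coarea formula there is a regular value $R\in[2,3]$ of $|x|$ such that $\Gamma=\partial S(R)$ satisfies
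\[
\int_\Gamma\frac{1+|A|^2}{\gamma}\le CE,\quad
\int_\Gamma\frac{|\nu_x|^2}{\gamma}\le C\eps E,\quad\text{hence}\quad
\int_\Gamma\frac{(1+|A|)|\nu_x|}{\gamma}\le C\kappa .
\]
Since $\gamma$ is the sine of the angle between $S$ and the cylinder $|x|=R$, the space curve $\Gamma$ has curvature at most $(1+|A|)/\gamma$. A component on which $|\nu_x|\geq\frac14$ would thus have total curvature at most $C\kappa$, contrary to Fenchel's theorem. On each component, $|\nu_x|^2$ oscillates by at most $2\int_\Gamma|A||\nu_x|\le C\kappa$. So $|\nu_x|\le\frac12$ on $\Gamma$. Each component therefore covers $\partial D_R$, and does so once because it is embedded in the cylinder. Let $N$ be the number of components.

Let $Y(x)$ be the smooth radial horizontal vector field with $\dv Y=\psi$. Then $\dv_SY=\psi+O(|\nu_x|^2)$ and $|\langle Y,\vec H\rangle|\le C_\psi|H||\nu_x|$. The flux of $Y$ through $\Gamma$ is $N\int_{D_R}\psi+O(\int_\Gamma|\nu_x|^2)$. The first variation formula now gives \eqref{eq:mass}. With $\psi=\pi^{-1}e^{-|x|^2}$ we get $N(1-e^{-4})\le2e^{\eps^2}+C\kappa$, so $N\le2$.

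(ii) The surface $S$ is a plane or a sphere. As it is connected, every component of $S(R)$ has boundary, and a component with one boundary circle is a disc. It remains to exclude that $N=2$ and $S(R)$ is an annulus. In that case, since $S$ has at most one end, one of the two circles bounds a compact disc $\Delta\subset S$ outside the annulus. This disc misses $\{|x|<R,\ |y|\le5\}$. Close it up by a graph over $D_R$ lying in $\{|y|\le\eps\}$. We obtain a closed embedded surface in $S\cup B_4$ which the segment from $(0,0,-5)$ to $(0,0,5)$ crosses exactly once. It encloses one of the two endpoints, contradicting $(*)$.

(iii) If $E\geq2$ or $\eps^{1/2}\geq\kappa_0/2$, this follows from (F5). Otherwise $\kappa\le2\eps^{1/2}\le\kappa_0$. Let $K$ be the Gauss curvature. If $N=0$, then $S(R)$ is empty or a sphere, and $\int_{S(R)}K\geq0$. If $N\geq1$, consider one of the discs. Along its boundary, the normalized tangential part of a fixed horizontal unit vector has covariant derivative at most $C|A||\nu_x|$, and the tangent of the boundary turns once relative to it. The total geodesic curvature is therefore $2\pi+O(\kappa)$, and $|\int K|\le C\kappa$ by Gauss--Bonnet. In both cases we conclude from $|A|^2=H^2-2K$.
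\end{proof}

We now prepare the proof of Theorem~\ref{thm:slab}. Let $\M$ be as in that theorem, so that $\lambda=2$ and, by (F3), all its blow-downs are double planes. For $Z=(X_0,t_0)\in\M$, let $h(Z,s)$ be the least width of a slab containing $M_t\cap B_s(X_0)$ for all $t\in[t_0-s^2,t_0]$. It is nondecreasing in $s$, and $h(Z,s)=o(s)$ as $s\to\infty$ by (F2).

Let $\eps_0$ be a small absolute constant, fixed in the next lemma. We say that $Z$ is \emph{flat above $r$} if $h(Z,s)\le\eps_0s$ for all $s\geq r$. We usually move $Z$ to the origin and write $h(s)$. A slab is then \emph{admissible at scale $s$} if its width is at most $2\eps_0s$ and it contains $M_t\cap B_s$ for all $t\in[-s^2,0]$.

\begin{lemma}\label{lem:sides}
One of the two components of the complement of $\M$, with time slices $\Omega_t$, is such that the following holds for every $Z\in\M$.
\begin{enumerate}[(i)]
\item Two slabs of widths $w,w'$ that are admissible at scale $s$ make an angle of at most $C(w+w')/s$.
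\item Suppose $Z$ is flat above $s$ and a horizontal slab is admissible at scale $s$. Then for $t\in[-s^2,0]$ this slab contains $\Omega_t\cap B_s$, and the surface $(8/s)M_t$ satisfies $(*)$. Whenever Lemma~\ref{lem:discs}(i) applies to this surface, $N$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale to $s=8$ and let the first slab be horizontal. By \eqref{eq:local} and \eqref{eq:area} there is a time $t\in[-4k_0^{-2},-2k_0^{-2}]$ with $\int_{M_t\cap B_8}H^2\le C$ and $\area(M_t\cap B_2)\geq c$. For small $\eps_0$, Lemma~\ref{lem:discs}(i) applies, and $N\geq1$ by \eqref{eq:mass}. So both slabs contain a graph over a horizontal circle of radius at least $2$. This gives (i).

When $s$ is large, the rescaled surface just used is close as a measure to a double plane, so $N=2$. Hence the two caps that the slab cuts from $B_s$ lie on the same side of $M_t$, at that time and so at all $t\in[-s^2,0]$. By (i), caps at consecutive dyadic scales overlap. Thus all large caps lie on one side, and we let $\Omega_t$ be the other. It is the side with zero volume density at infinity, so it does not depend on $Z$.

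For (ii), take the given slab and optimal slabs at the scales $s_k=2^ks$, $k\geq1$. By (i) their unit normals $e_0,e_1,\dots$ can be chosen with $|e_{k+1}-e_k|\le C\eps_0$. For small $\eps_0$, the segment from $\frac58s_ke_k$ to $\frac58s_{k+1}e_{k+1}$ lies in $B_{s_{k+1}}$ and misses both $\overline B_{s/2}$ and the slab at scale $s_{k+1}$. These segments, and their reflections through the origin, form two paths to infinity which avoid $M_t$ and end up in the large caps. This proves $(*)$ and shows that both caps of $B_s$ lie outside $\Omega_t$. The last fact forces $N$ to be even.
\end{proof}

From now on $\nu$ points out of $\Omega_t$. The next lemma shows that a small height forces a small curvature integral, with a power rate. This fails for the catenoid.

\begin{lemma}\label{lem:curv}
Let $0\in\M$ be flat above $1$, and suppose $|y|\le\eps(1+|X|+\sqrt{-t})^2$ on $M_t$ for $t\le0$. Let $0<\theta<1$. If $\eps$ is small in terms of $\theta$, then:
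\begin{enumerate}[(i)]
\item at some time $t_1\in[-\theta,-\theta/2]$, every vertical line over $D_L$, where $L=\eps^{-1/10}$, meets $M_{t_1}\cap B_{8L}$ at least twice;
\item with $C$ and $c$ depending only on $\theta$,
\[
\int_{-1/\theta}^{-\theta}\int(1+|X|^2)|\nu_x|^2\rho\le C\eps^2,\qquad
\int_{-1/\theta}^{-\theta}\int|A|^2\rho\le C\eps^{c}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Constants here may depend on $\theta$. On the flow in $B_{8L}\times[-64L^2,0]$ we have $|y|\le C\eps L^2$, so Lemma~\ref{lem:sides}(ii) applies with $s=8L$. By \eqref{eq:local} we can choose $t_1$ with $\int_{M_{t_1}\cap B_{8L}}H^2\le CL^2$. For the surface $M_{t_1}/L$ we then have $\kappa\le C(\eps L)^{1/2}L^2=C\eps^{1/4}$. If $N=0$, then \eqref{eq:mass} gives $\area(M_{t_1}\cap B_L)\le C\kappa L^2\le C\eps^{1/20}$, contradicting \eqref{eq:area}. So $N=2$. Each of the two discs of Lemma~\ref{lem:discs}(ii) projects with degree $\pm1$ onto a disc containing $D_L$. This is (i).

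The first estimate in (ii) follows by summing \eqref{eq:local} over unit balls. By (i) and the height bound, $\int_{M_{t_1}}\rho\geq2-C\eps^2$. Since $\lambda=2$, (F1) gives $\int_{-\infty}^{-\theta}\int\phi^2\rho\le C\eps^2$. As $|\langle X,\nu\rangle|\le|x||\nu_x|+|y|$, it follows that
\[
\int_{-1/\theta}^{-\theta}\int H^2\rho\le C\eps^2 .
\]
Define $\Lambda$ by $\Lambda^2=\frac{\theta}{16}\log\frac1\eps$. On $B_{8\Lambda}\times[-1/\theta,-\theta]$ we have $\rho\geq c\,\eps$, so the spacetime integral of $H^2$ over this set is at most $C\eps$. Lemma~\ref{lem:discs}(iii) applies to $M_t/\Lambda$, again by Lemma~\ref{lem:sides}(ii). It bounds the spacetime integral of $|A|^2$ over $B_{2\Lambda}$ by $C\eps+C(\eps\Lambda)^{1/2}$. By \eqref{eq:local}, the contribution to $\iint|A|^2\rho$ from outside $B_{2\Lambda}$ is at most $Ce^{-\theta\Lambda^2/2}=C\eps^{\theta^2/32}$.
\end{proof}

We measure the distance between the two sheets by the Gaussian volume
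\[
V(Z,r)=\int_{\Omega_{t_0-r^2}}\rho_Z\,dX ,
\]
which has the dimension of a length. We call a scale $r$ \emph{doubling} for $Z$ if $h(2^kr)\le3^kh(r)$ for all integers $k\geq0$.

\begin{lemma}\label{lem:volume}
For every $\eta>0$ there is $\eps_1\in(0,\eps_0]$ such that the following holds. If $Z$ is flat above $r$, the scale $r$ is doubling, and $h(r)\le\eps_1r$, then
\begin{gather}
|V(2r)-V(r)|\le Ch(r)\big(h(r)/r\big)^c,\label{eq:incr}\\
h(r)\le(1+\eta)V(r),\qquad V(r)\le(1+\eta)h(r/2).\label{eq:compare}
\end{gather}
\end{lemma}

\begin{proof}
Normalize $Z=0$, $r=1$ and put $\eps=h(1)$. This is positive, since $r$ is doubling and $\M$ is not a plane. Let the optimal slab at scale $1$ be horizontal. By Lemma~\ref{lem:sides}, the optimal slab at scale $2^k$ makes an angle of at most $C(3/2)^k\eps$ with it. As $3<2^{5/3}$,
\begin{equation}\label{eq:growth}
|y|\le C\eps\,(1+|X|+\sqrt{-t})^{5/3}\quad\text{on }\overline\Omega_t,\ t\le0 .
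\end{equation}
In particular Lemma~\ref{lem:curv} applies.

In $\R^3$ we have $(\partial_t+\Delta)\rho=-\rho/2\tau$. The divergence theorem therefore gives
\[
\frac{d}{dt}\int_{\Omega_t}\rho=-\frac1{2\tau}\int_{\Omega_t}\rho-\int_{M_t}\phi\rho,\qquad
\int_{M_t}y\nu_y\rho=\int_{\Omega_t}\Big(1-\frac{y^2}{2\tau}\Big)\rho .
\]
On $M_t$ we have $\dv(\rho\nabla y)=-(\phi\nu_y+y/2\tau)\rho$. Multiply this by $\nu_y$, integrate by parts and combine with the two identities above:
\[
\frac{d}{dt}\int_{\Omega_t}\rho=-\int_{M_t}\big(A(\nabla y,\nabla y)+\phi|\nu_x|^2\big)\rho-\frac1{4\tau^2}\int_{\Omega_t}y^2\rho .
\]
By Cauchy--Schwarz, Lemma~\ref{lem:curv}(ii) and \eqref{eq:growth}, the integral of the right side over $t\in[-4,-1]$ is $O(\eps^{1+c})$. This is \eqref{eq:incr}.

To prove \eqref{eq:compare}, consider a sequence of such normalized flows with $\eps\to0$. We omit the index and pass to subsequences freely.

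\emph{Step 1: the limit is affine.} Let $\varphi\in C_c^\infty(\R^2)$, and let $f$ be $y$ or $y\nu_y$. Integrating over $M_t\cap\{|y|<1\}$,
\[
\frac{d}{dt}\int f\varphi=\int\varphi\,(\partial_t-\Delta)f+f\big(\Delta_x\varphi-D^2\varphi(\nu_x,\nu_x)-2H\langle\nu_x,D\varphi\rangle-H^2\varphi\big).
\]
Moreover $(\partial_t-\Delta)y=0$ and $(\partial_t-\Delta)(y\nu_y)=|A|^2y\nu_y-2A(\nabla y,\nabla y)$. By Lemma~\ref{lem:curv}(ii), all terms other than $f\Delta_x\varphi$ contribute $o(\eps)$ over compact intervals of negative times. So the measures
\[
\varphi\mapsto\eps^{-1}\int y\varphi,\qquad \varphi\mapsto\eps^{-1}\int y\nu_y\varphi=\eps^{-1}\int_{\Omega_t\cap\{|y|<1\}}\varphi
\]
converge, locally uniformly in $t<0$, to solutions $a$ and $w$ of the heat equation on $\R^2\times(-\infty,0)$. By \eqref{eq:growth} these grow with order at most $5/3$. Hence they are affine functions of $x$ alone. Since $w\geq0$, it is a constant. It also follows that $V(1)=\eps(w+o(1))$.

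\emph{Step 2: strong convergence at one time.} Choose times $t'\in[-3,-2]$ at which $\int|A|^2\rho\to0$ and $\int|\nu_x|^2\rho\le C\eps^2$. Fix a large $k$ and apply Lemma~\ref{lem:discs} to $M_{t'}/k$. By \eqref{eq:area} and parity, $N=2$. We obtain an upper disc $\Delta^+$ and a lower disc $\Delta^-$ in $M_{t'}$ over some $D_R$, $R\in[2k,3k]$, with total area $2\pi R^2+o(1)$ and with $\int_{\Delta^\pm}\nu_y=\pm\pi R^2$. So $\int_{\Delta^\pm}(1\mp\nu_y)\to0$, and outside a subset of area $o(1)$ each disc is the only preimage of its projection.

Define $g^\pm\in L^1(D_R)$ by $\int g^\pm\varphi\,dx=\pm\int_{\Delta^\pm}y\nu_y\varphi$. Then $y=g^\pm(x)$ on $\Delta^\pm$ outside a set of area $o(1)$. For $\varphi\in C_c^\infty(D_R)$ and $i=1,2$, Stokes' theorem gives $\int_{\Delta^\pm}y\nu_y\partial_i\varphi=\int_{\Delta^\pm}\nu_i\varphi$. Thus $g^\pm/\eps$ is bounded in $BV$, and converges in $L^1(D_{2k})$. By Step 1 the two limits have sum $a$ and difference $w$. Hence $y/\eps-(a\pm w)/2\to0$ in $L^1$ on the part of $\Delta^\pm$ over $D_{2k}$.

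\emph{Step 3: conclusion.} The function $f=(|y-\eps a(x)/2|-\eps w/2)_+$ is convex on $\R^3$. By Step 2 for all $k$ and by \eqref{eq:growth}, $\int_{M_{t'}}f\rho_{Z'}=o(\eps)$ uniformly for $Z'\in B_1\times[-1,0]$. By (F1), $f=o(\eps)$ on the flow in $B_1\times[-1,0]$. Therefore $\eps=h(1)\le\eps(w+o(1))$. In particular $w\geq1$, and the first inequality in \eqref{eq:compare} follows.

By Step 1, the set $\Omega_{-1/8}\cap B_{1/2}$ has volume $\eps(\pi w/4+o(1))$. It lies in the optimal slab at scale $1/2$, because the two remaining caps of $B_{1/2}$ miss the surface and have definite volume. So its volume is at most $\pi h(1/2)/4$. This gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slab}]
\emph{Step 1: the slab.} Take $\eps_1$ from Lemma~\ref{lem:volume} with $\eta=1/10$. Fix $Z\in\M$, and $r_0$ such that $h(s)\le\eps_1s$ for $s\geq r_0$. Let $r\geq r_0$. The sequence $3^{-k}h(2^kr)$ tends to zero, so it has a largest term, and the corresponding scale $2^kr$ is doubling. If $2s\geq r_0$ is doubling, then $h(2s)\le\frac54h(s)$ by \eqref{eq:compare}, so $s$ is doubling too. By downward induction, every $r\geq r_0$ is doubling and satisfies $h(2r)\le\frac54h(r)$.

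Thus $h(2^kr)/2^kr$ decays geometrically. By \eqref{eq:incr} and \eqref{eq:compare}, the numbers $|V(2^{k+1}r)/V(2^kr)-1|$ are summable. So $V$ is bounded along dyadic scales, and therefore $h$ increases to a finite limit $d>0$. Letting $\eta\to0$ in \eqref{eq:compare} shows $V(r)\to d$. Summing \eqref{eq:incr} once more,
\[
|V(Z,r)-d|\le Cd\,(d/r)^c\qquad(r\geq r_0).
\]
The flow up to time $t_0$ lies in a slab of width $d$ and in no thinner one. By comparison with large spheres, a slab containing one time slice contains all later ones. Hence $d$ is independent of $Z$, and we normalize the slab to be $\{|y|\le1\}$. The strong maximum principle gives $|y|<1$.

Now $h(Z,s)\le2$ for every $Z\in\M$, so \emph{one value of $r_0$ works for all $Z$}. Also $\Omega_t$ lies in the slab. Put $G_Z=(4\pi\tau)^{-1}e^{-|x-x_0|^2/4\tau}\geq\rho_Z$. For $Z\in\M$, $r\geq r_0$ and $b\in\R$, we obtain at time $t=t_0-r^2$
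\begin{equation}\label{eq:thick}
2-Cr^{-c}\le\int_{\Omega_t}G_Z=\int_{M_t}(y-b)\nu_yG_Z\le\int_{M_t}|y-b|\,G_Z .
\end{equation}

\emph{Step 2: vanishing of the dissipation.} Consider a sequence of points $Z\in\M$ and scales $r\to\infty$. Translate horizontally and in time so that $x_0=0$ and $t_0=0$, and write $G=G_Z$. To finish the proof, it suffices to show that the flows $t\mapsto M_{t-r^2}$ subconverge smoothly to the static planes $y=\pm1$.

With $\phi_0=H-\langle x,\nu_x\rangle/2\tau$, the computation behind (F1) gives for $f=1$ and $f=y^2$
\begin{equation}\label{eq:G}
\frac{d}{dt}\int fG=\int\Big((\partial_t-\Delta)f-f\phi_0^2+f\,\frac{|\nu_x|^2}{2\tau}\Big)G .
\end{equation}
By the entropy bound, $\int y^2G\le\int G\le2e^{1/4\tau}$. Apply Lemma~\ref{lem:curv}(i) to the flow centered at $Z$ and rescaled by $1/r$, with $\theta=1/4$ and $\eps=2/r$. We find a time $t_1\in[-r^2/4,-r^2/8]$ at which the surface covers the disc of radius $r(r/2)^{1/10}$ twice. At that time, using also \eqref{eq:thick},
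\[
\int G\geq2-o(r^{-2}),\qquad \int y^2G\geq\int(2|y|-1)G\geq2-o(1).
\]
For $f=y^2$ and $\tau\geq1$, the right side of \eqref{eq:G} is at most $-\int|\nu_x|^2G$. Therefore $\int_{-\infty}^{t_1}\int|\nu_x|^2G=o(1)$. Inserting this in \eqref{eq:G} with $f=1$ gives $\int_{-\infty}^{t_1}\int\phi_0^2G=o(r^{-2})$. On $B_{kr}\times[-2r^2,-r^2/2]$ we have $G\geq c_kr^{-2}$ and $H^2\le2\phi_0^2+C_kr^{-2}|\nu_x|^2$. So for every fixed $k$,
\begin{equation}\label{eq:diss}
\int_{-2r^2}^{-r^2/2}\int_{M_t\cap B_{kr}}H^2\longrightarrow0 .
\end{equation}

\emph{Step 3: the limit.} By \eqref{eq:diss}, the flows $M_{t-r^2}$ subconverge to a stationary integral varifold $\mu$ that does not depend on time. It lies in the slab and has entropy at most $2$. The inequality $\int|\nabla y|^2\zeta^2\,d\mu\le4\int y^2|\nabla\zeta|^2\,d\mu$, with logarithmic cutoff functions $\zeta$, shows that its tangent planes are horizontal. So $\mu$ is a sum of at most two horizontal planes.

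By \eqref{eq:diss} there is a time $t'\in[-r^2,-r^2+1]$ at which $\int H^2\le1$ over $B_{16k_0r}$. Apply Lemma~\ref{lem:discs} to $M_{t'}/2k_0r$; condition $(*)$ is obvious in a slab. By \eqref{eq:area}, $N\geq1$, so $M_{t'}$ meets the vertical axis. We use \eqref{eq:thick} at this point of $\M$, with a fixed scale $R\geq r_0$, and pass to the limit. It shows that the sum of $|y-b|$ over the planes of $\mu$ is at least $2-CR^{-c}$, for all $b$ and $R$. Hence $\mu$ consists of the planes $y=1$ and $y=-1$. Both have multiplicity one, so the convergence is smooth.
\end{proof}

We turn to convexity. In the next three lemmas $\M$ is normalized as in Theorem~\ref{thm:slab}, and $K_t=\overline\Omega_t$. A \emph{limit flow} is a limit, for $t\le0$, of horizontal and time translates of $\M$ by which points $Z_j\in\M$ are brought to converge to a point at time $0$. The \emph{curvature scale} at $Z\in\M$ is the largest $r\le1$ such that $|A|\le1/r$ on the flow in $B_r(X_0)\times[t_0-r^2,t_0]$.

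\begin{lemma}\label{lem:limits}
There are $\delta,\sigma\in(0,\frac1{10})$ such that:
\begin{enumerate}[(i)]
\item $\Theta(Z,\delta)\le2-\delta$ for all $Z\in\M$. Consequently, every tangent flow of a limit flow is a plane, sphere or cylinder of multiplicity one.
\item At points of $\M$ with $|y|\geq1-3\sigma$, the curvature scale is at least $\sigma$, and $y\nu_y\geq\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
If no $\delta$ works, some limit flow has $\Theta\equiv2$ at one of its points, and so is self-similar. Being in a slab, it lies in one plane. This contradicts Theorem~\ref{thm:slab}. The consequence follows from (F3).

For (ii), take any $Z_j\in\M$ with $y_j\to1$; the case $y_j\to-1$ is symmetric. The tangent flow of the limit flow at the limit point lies in a halfspace, so it is a plane. Hence the convergence is smooth near that point. The limit surface is tangent to the plane $y=1$, and the region above it is outside $\Omega_t$. So the curvature scales at $Z_j$ are bounded below and $\nu_y(Z_j)\to1$. This proves (ii) for some $\sigma$.
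\end{proof}

We call $\{|y|\le1-\sigma\}$ the \emph{core}. By Lemma~\ref{lem:limits}(ii), a vertical line meets $M_t\cap\{y\geq1-3\sigma\}$ at most once, and in this region $K_t$ is the part below $M_t$. The same holds symmetrically near $y=-1$.

Let $s_0=s(\sigma/2)$. Every point of $K_{t_0}$ is on a vertical line that meets $M_{t_0}$. So Theorem~\ref{thm:slab} gives
\begin{equation}\label{eq:invade}
(x_0,y_0)\in K_{t_0},\ t\le t_0-s_0\quad\Longrightarrow\quad \overline D_1(x_0)\times[-1+\sigma,1-\sigma]\subset\Omega_t .
\end{equation}
By iteration, $\overline D_k(x_0)\times\{0\}\subset\Omega_t$ for $t\le t_0-ks_0$. Applying Theorem~\ref{thm:slab} again, we obtain the following.
\begin{equation}\label{eq:cone}
\parbox{0.85\textwidth}{If a limit flow meets the vertical axis at time $0$, then for $t\ll0$ its part over $\{|x|\le3|t|/4s_0\}$ consists of two smooth graphs $u^\pm(\cdot,t)$, and $u^\pm\to\pm1$ uniformly as $t\to-\infty$.}
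\end{equation}

\begin{lemma}\label{lem:lids}
Let $\ell>0$ and let $v$ be a horizontal vector. If the part of $K_t+v$ in the core is contained in $K_{t-\ell}$ for all $t<T$, then $K_t+v\subset K_{t-\ell}$ for all $t<T$.
\end{lemma}

\begin{proof}
By symmetry we consider only $y>0$. Let $\eta$ be the supremum of $y_1-y_2$ over all $t$ and all pairs $(x,y_1)\in M_t+v$, $(x,y_2)\in M_{t-\ell}$ with $y_1,y_2\geq1-3\sigma$. By the hypothesis and the description of $K_t$ above, it suffices to exclude $\eta>0$. Note that $y_1>y_2$ implies $y_2\geq1-\sigma$. Otherwise the points just above $(x,y_2)$ would be core points of $K_t+v$ outside $K_{t-\ell}$.

Suppose $\eta>0$, and translate along a maximizing sequence. We obtain two limit flows which at time $0$ meet the vertical axis at heights $y_2+\eta$ and $y_2\geq1-\sigma$. The set of times $t\le0$ at which this happens, for some $y_2\geq1-\sigma$, is closed. Near such a pair of points, the two flows are smooth graphs $u_1,u_2$ by Lemma~\ref{lem:limits}(ii), and $u_1-u_2\le\eta$. By the strong maximum principle, $u_1-u_2=\eta$ in a backward parabolic neighborhood, and so $u_2\geq1-\sigma$ there. Thus the set of times is all of $(-\infty,0]$. The second limit flow then meets the axis at a height in $[1-\sigma,1-\eta]$ at all times, contradicting \eqref{eq:cone}.
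\end{proof}

For $0<\ell\le s_0$ consider the statement
\[
P(\ell):\qquad K_t+v\subset K_{t-\ell}\quad\text{for all $t<T$ and all horizontal $v$ with $|v|\le\ell/2s_0$}.
\]
The horizontal translations are included in order to keep contact points away from the singularities of limit flows.

\begin{lemma}\label{lem:strict}
If $P(\ell)$ holds, there is $d>0$ such that, for all these $t$ and $v$, every core point of $K_t+v$ has distance at least $d$ from $M_{t-\ell}$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $t_j$ and $v_j\to v$, and core points $(x_j,y_j)\in K_{t_j}+v_j$ whose distance to $M_{t_j-\ell}$ tends to zero. By $P(\ell)$, their distance to $M_{t_j}+v_j$ tends to zero as well. Let $\M^1$ and $\M^2$ be limits of $M_{t+t_j}+v_j-x_j$ and $M_{t+t_j-\ell}-x_j$. Then
\begin{equation}\label{eq:shift}
\M^2_t=\M^1_{t-\ell}-v .
\end{equation}
The set $\mathcal C$ of common points of $\M^1$ and $\M^2$ is closed, and it contains a core point $(0,y_0)$ at time $0$.

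\emph{Step 1: the points of $\mathcal C$ are regular for both flows.} At such a point take tangent flows of both, along the same scales. By Lemma~\ref{lem:limits}(i) and a diagonal argument, the rescaled domains $K_t$ at rescaled time $-1$ converge smoothly to closed domains $Q^1,Q^2$. Each is bounded by a plane through the origin, or by a sphere or cylinder centered at the origin. Rescaling the disc of translations in $P(\ell)$ shows that $Q^1+v'\subset Q^2$ for all $v'$ in a closed horizontal halfplane containing $0$.

So $Q^2$ contains a halfplane, and is not a solid ball or cylinder. The complement of $Q^1$ contains a halfplane too, so $Q^1$ is not the exterior of a ball or cylinder. Hence $0\in Q^1$, and $0$ is an interior point unless $Q^1$ is a halfspace. Likewise $0$ is not an interior point of $Q^2$, and $0\notin Q^2$ unless $Q^2$ is a halfspace. Since $Q^1\subset Q^2$, both are halfspaces.

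The two flows are ordered. By the strong maximum principle they therefore coincide in a backward parabolic neighborhood of each point of $\mathcal C$.

\emph{Step 2: $\mathcal C$ contains both sheets at early times.} Fix $t_*<0$. The functions
\[
\psi_\pm=\pm(y-y_0)-\frac{\sigma}{8|t_*|}\big(|x|^2+4t\big)
\]
satisfy $(\partial_t-\Delta)\psi_\pm\le0$ along any flow, tend to $-\infty$ as $|x|\to\infty$ in the slab, and vanish at $(0,y_0)$ at time $0$. By Step 1 the weak maximum principle holds on $\mathcal C$. So for each sign, $\mathcal C$ has a point at time $t_*$ with $\psi_\pm\geq0$. There $|x|^2\le20|t_*|/\sigma$ and $\pm y\geq-1+\sigma/2$.

For $t_*\ll0$, \eqref{eq:cone} shows that one of these points lies on the upper graphs of both flows, and the other on both lower graphs. As $\mathcal C$ is open and closed in each of these connected graphs, the graphs of $\M^1$ and $\M^2$ coincide.

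\emph{Step 3: contradiction.} By \eqref{eq:shift}, the graphs of $\M^1$ now satisfy $u^\pm(x,t)=u^\pm(x+v,t-\ell)$ for $t\ll0$ and $|x|\le3|t|/4s_0$. This region is mapped into itself by $(x,t)\mapsto(x+v,t-\ell)$, because $|v|\le\ell/2s_0$. Iterating and using \eqref{eq:cone}, we find $u^\pm\equiv\pm1$. By Lemma~\ref{lem:limits}(ii) and the strong maximum principle, $\M^1$ contains both planes $y=\pm1$ at early times, as isolated components. The remainder is an ancient integral Brakke flow. It is empty, since otherwise it would add at least $1$ to the Gaussian density at infinity, which is at most $2$.

The support of a Brakke flow stays within the level set flow of any earlier time slice \cite{I1}, and two parallel planes are static under level set flow. So $\M^1$ never enters the open slab. This contradicts the core point at time $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
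By (F3), a blow-down of $\M$ is a multiple of a plane, sphere or cylinder, and its Gaussian area is $\lambda$. If the multiplicity is one, $\M$ is convex by (F4). Since $2\sqrt{2\pi/e}>3$, the only other possibilities are a double sphere and a double plane. In the case of the double sphere $\lambda=8/e$. For $t\ll0$ the connected surface $M_t$ then meets $B_{3\sqrt{-t}}$ but not its boundary, so it is compact, and so are all later slices.

It remains to treat the double plane, where Theorem~\ref{thm:slab} and the preceding lemmas apply.

\emph{Step 1: mean convexity.} By \eqref{eq:invade} and Lemma~\ref{lem:lids}, $P(s_0)$ holds. The set of $\ell\in(0,s_0]$ for which $P(\ell)$ holds is relatively closed. Suppose $P(\ell)$ holds, and let $d$ be as in Lemma~\ref{lem:strict}. By comparison with spheres of radius $d$, the core points of $K_t+v$ lie in $K_{t-\ell'}$ whenever $\ell'>0$ and $\ell-d^2/4<\ell'\le\ell$. By Lemma~\ref{lem:lids}, $P(\ell')$ holds. Hence $P(\ell)$ holds for all $\ell\in(0,s_0]$, and so $H\geq0$.

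Moreover $H>0$ at the core points of $\M$, and at those regular points of limit flows which are limits of core points. Otherwise, by the strong maximum principle, the flow would be static in a backward neighborhood of the point. That contradicts Lemma~\ref{lem:strict} for small $\ell$ and $v=0$.

Let $k_1\le k_2$ be the principal curvatures, and let $m\in[-\infty,0]$ be the smaller of $0$ and the infimum of $k_1/H$ over all core points of $\M$.

\emph{Step 2: if $m>-\infty$, then $k_1\geq mH$ on all of $\M$.} Let $\eta>0$. Where $|y|\geq1-2\sigma$, the function $\psi=H+\eta|\nu_y|\geq\eta/2$ solves $(\partial_t-\Delta)\psi=|A|^2\psi$, and $k_1/\psi$ is bounded, by Lemma~\ref{lem:limits}(ii). In the core, $k_1/\psi\geq m$. If the infimum of $k_1/\psi$ over $\{|y|\geq1-2\sigma\}$ were less than $m$, a minimizing sequence would have $|y|>1-\sigma$. It would produce a smooth piece of a limit flow on which $k_1/\psi$ attains a negative minimum. This is excluded by Lemma~\ref{lem:appendix} in the Appendix. So $k_1\geq m\psi$, and we let $\eta\to0$.

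\emph{Step 3: $m=0$.} Suppose $m<0$, and take core points $Z_j$ with $k_1/H\to m$. Let $r_j$ be their curvature scales.

If $r_j\to0$, rescale by $1/r_j$ about $Z_j$. By Lemma~\ref{lem:limits}(i) the limit has entropy at most $2-\delta$, so its blow-down has multiplicity one by (F3), and (F4) applies. The convergence is smooth near the origin, by the choice of $r_j$. The limit is not a plane, since then the convergence would be smooth everywhere and the curvature scales would be much larger than $r_j$. So it is convex with $H>0$, which gives $\liminf(k_1/H)(Z_j)\geq0$. This is a contradiction.

Hence, along a subsequence, $r_j$ is bounded below and $Z_j$ converges after translation to a regular point of a limit flow. By Step 1, $H>0$ there. So $m$ is finite, and $k_1/H=m$ at this point. By Step 2 this is a minimum of $k_1/H$, contradicting Lemma~\ref{lem:appendix} with $\psi=H$.

Thus $m=0$, and $k_1\geq0$ everywhere by Step 2. A connected domain with smooth, locally convex boundary is convex, so $\M$ is convex.
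\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reach}]
If the blow-down has multiplicity one, we use the list in (F4), in which the cylinder is not simply connected. The domains enclosed by the sphere, the oval and the bowl exhaust $\R^3$. Otherwise the blow-down is a double plane and the flow is convex. Its domains exhaust the open slab by \eqref{eq:invade}, iterated, and Theorem~\ref{thm:slab}. In all nonplanar cases $H>0$, so the domains are strictly nested and $\mathcal R=\bigcup_t\Omega_t\setminus\bigcap_t\Omega_t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spheres}]
Convexity is Theorem~\ref{thm:convex}. Compact convex ancient flows in a slab of $\R^3$ are symmetric across the midplane of the smallest slab, by \cite{BLT2}. If such a flow is rotationally symmetric, its axis is perpendicular to the slab, and it is the ancient pancake by \cite[Theorem 1.2]{BLT1}. The other cases are listed in Corollary~\ref{cor:reach}.
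\end{proof}

\section{Appendix}

For completeness we prove the form of the strong maximum principle used above. The case $\psi=H$ is well known; compare \cite{W2,SX}.

\begin{lemma}\label{lem:appendix}
Consider a smooth mean curvature flow of surfaces with $H\geq0$ in a backward parabolic neighborhood of a point $Z$. Let $\psi>0$ solve $(\partial_t-\Delta)\psi=|A|^2\psi$. Then $k_1/\psi$ cannot attain a negative minimum at $Z$.
\end{lemma}

\begin{proof}
Suppose it attains a minimum $m<0$ there. Near $Z$ we have $k_1<0<k_2$, so $k_1$ and a principal frame $e_1,e_2$ are smooth. The evolution equation of $A$ gives, for $f=k_1-m\psi\geq0$,
\[
(\partial_t-\Delta)f=|A|^2f+\frac{2}{k_2-k_1}\sum_{i=1}^2\big(\nabla_iA(e_1,e_2)\big)^2 .
\]
Since $f(Z)=0$, the strong maximum principle shows that $f$ vanishes near $Z$. Then so does $\nabla_iA(e_1,e_2)=(k_1-k_2)\langle\nabla_ie_1,e_2\rangle$. The frame is therefore parallel and the Gauss curvature is zero, contradicting $k_1k_2<0$.
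\end{proof}

\end{document}
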